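# First order quasilinear equations driven by space-time white noise

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a Wong–Zakai type theorem for $\partial_tu+a(u)\partial_xu=\xi$, with $\xi$ space-time white noise in $1+1$ dimensions. The equation is scaling critical, the noise is not attenuated, and $a$ is an arbitrary bounded measurable function. After subtracting a single constant speed, the approximations converge to the solution of the linear equation. The main tool is a comparison principle for the effective flux across scales, which needs neither convexity nor an invariant measure.

**Contents.** 1. Introduction. 2. Coarse-graining the flux. 3. Proof of the main theorem.

## 1 Introduction

We determine what is meant by the equation
$$\partial_tu+a(u)\partial_xu=\xi\tag{1.1}$$
on $\mathbb R_+\times\mathbb R$, where $a$ is bounded and $\xi$ is space-time white noise. The nonlinearity is read as $\partial_xf(u)$ with $f'=a$.

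The map $u\mapsto u(\ell\,\cdot,\ell\,\cdot)$ leaves (1.1) invariant in law. So the nonlinearity does not weaken at small scales, and the theories of subcritical singular SPDEs do not apply. Fix an even smooth probability density $\rho$ of compact support, and let $\xi^\varepsilon$ be the spatial convolution of $\xi$ with $\varepsilon^{-1}\rho(\cdot/\varepsilon)$. With this forcing there is a unique entropy solution, the limit of viscous approximations with smooth fluxes.

**Theorem 1.1.** *Let $a=f'$ be bounded and measurable, and let $0\le\nu_\varepsilon\to0$. There are deterministic constants $c_\varepsilon$, with $|c_\varepsilon|\le\|a\|_\infty$, that have the following property. For $u_0\in L^\infty(\mathbb R)$, let $u^\varepsilon$ be the entropy solution of*
$$\partial_tu^\varepsilon+\partial_xf(u^\varepsilon)=\nu_\varepsilon\partial_x^2u^\varepsilon+c_\varepsilon\partial_xu^\varepsilon+\xi^\varepsilon,\qquad u^\varepsilon(0)=u_0.$$
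*Then for every $\varphi\in C_c^\infty(\mathbb R)$,*
$$\langle u^\varepsilon(t),\varphi\rangle\longrightarrow\langle u_0,\varphi\rangle+\xi(\mathbf 1_{[0,t]}\otimes\varphi)$$
*in probability, locally uniformly in $t$. If the odd part of $f(p)-cp$ is bounded, one may take $c_\varepsilon=c$.*

Thus white noise reduces every scalar conservation law with bounded speeds to linear transport. For periodic $a$, the speed is the mean of $a$. If $a$ converges integrably to $a_\pm$ at $\pm\infty$, it is $(a_++a_-)/2$.

Our starting point is Gerencsér's theorem [G] on the subcritical equation $\partial_tu-a(u)\partial_x^2u=\xi$, which builds on [GH] and followed [OW]. There, local counterterms lead to a nonlinear limit. The subcritical quasilinear theory has since been developed much further [OSSW, BHK, BGN, BD]. At criticality, results have mostly required logarithmically attenuated noise [CSZ, DG, DGr], a Gaussian invariant measure [CMT, CKM], or a dissipative nonlinearity, as in the triviality theorem of [HRW]. None of these is available for (1.1).

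Stochastic conservation laws are well understood for spatially regular forcing [EKMS, DV]. White forcing appears in the sandpile model of [HK]. Homogenisation of the integrated equation with a single noise scale is studied in [S] for convex $f$, and in [ATY] for nonconvex $f$ in static media. The closest rigorous work is that of Otto, Palmieri and Wagner [OPW], refined in [OP], on a variational problem that corresponds to quadratic $f$. It descends from [LS, DW], and we use one of its theorems. We know of no published convergence theorem for (1.1).

The difficulty is that the flux seen at a given scale is an unknown, nonconvex function, and could a priori remain nonlinear at all scales. We exclude this in two stages.

At large amplitudes the noise is comparatively weak. Section 2 shows that the effective flux then obeys a comparison principle with $\partial_sg=\gamma(\partial_p^2g)^{1/3}$, the graph form of the affine curvature flow [AGLM]. Here $s$ is proportional to the logarithm of the scale. An improvement of flatness argument in the style of [AL] makes the effective flux affine up to an arbitrarily small power.

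Amplitudes of order one are strongly coupled and need another idea. A perturbation that travels at nearly the largest possible speed must travel along a nearly straight line. A Cameron–Martin shift of bounded cost then places a large amplitude on that line, which contradicts the first stage. This use of the noise against a bound on its response is inspired by [AW].

### 1.1 Generalisations

- The proof uses only the bound on $a$, so $a$ may depend on $\varepsilon$. Hence no counterterm $\partial_xf_\varepsilon(u)$ with uniformly Lipschitz $f_\varepsilon$ produces a nonlinear limit.
- No relation between $\nu_\varepsilon$ and $\varepsilon$ is imposed. One may remove the mollification first and the viscosity afterwards.
- Some growth condition is necessary. For $a(u)=u$, adding a constant to $u_0$ changes the speed by that constant, by Galilean invariance.
- We obtain no rate of convergence. We do not treat systems or higher dimensions, as the proof uses both the comparison principle and the order of the line.

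## 2 Coarse-graining the flux

### 2.1 The setup

For $\delta\in(0,1]$, a *$\delta$-system* consists of:

- a smooth $f$ with $|f'|\le1$;
- a viscosity $\nu\in(0,\delta]$;
- an even, compactly supported Fourier multiplier $\mu$ with values in $[-1,1]$ that equals $1$ on $[-1/\delta,1/\delta]$.

We write $u=h_x$, where
$$dh=(\nu h_{xx}-f(h_x))\,dt+dW,\qquad\partial_t\partial_xW=\mu(D)\xi.\tag{2.1}$$
For continuous data of at most linear growth, (2.1) is solved pathwise by Picard iteration.

Let $W_I$ be the part of $W$ with frequencies $|k|\in I$. If $I\subset[1,\infty)$, it is taken stationary in $x$, with spectral density $t\mu(k)^2/(2\pi k^2)$ at time $t$. The part $W_{[0,1)}$ is normalised to vanish at $x=0$.

If $h^p$ is the solution with datum $px$, translation invariance gives
$$\mathbb Eh^p(t,x)=px-t\,m_t(p).$$
This defines the *effective flux* $m_t$. Replacing $f$ by $f-cp$ replaces $m_t$ by $m_t-cp$. The *rescaling by $\ell$*, $h\mapsto\ell^{-1}h(\ell\,\cdot,\ell\,\cdot)$, gives a $\delta/\ell$-system whose $m_1$ is the original $m_\ell$. Changing the normalisation of $W$ only adds a centred function of time to $h$.

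Let $h,h'$ solve (2.1) with potentials $W$ and $W+\Psi$, where $\Psi(0)=0$. Then $f(h'_x)-f(h_x)=\beta\,(h'-h)_x$ with $|\beta|\le1$, and so
$$(h'-h)(t,x)=\Psi(t,x)+\mathsf E\Big[(h'-h)(0,\bar X_0)+\int_0^t(\nu\Psi_{xx}-\beta\Psi_x)(s,\bar X_s)\,ds\Big].\tag{2.2}$$
Here $\bar X$ is a backward diffusion from $(t,x)$, with diffusivity $\nu$ and drift bounded by $1$. The symbols $\mathsf E,\mathsf P$ refer to its Brownian motion only. In particular $m_t$ is $1$-Lipschitz.

For infinitesimal perturbations $\beta=f'(u)$, and the response of $h(t,x)$ to a source $\Phi$ is $\int_0^t\mathsf E\Phi(s,\bar X_s)\,ds$. The *particle* $X^{s,y}$ is the solution of
$$dX_t=f'(u(t,X_t))\,dt+\sqrt{2\nu}\,dB_t,\qquad X_s=y.$$
Particles driven by the same $B$ do not cross. Moreover
$$\mathsf P(\bar X_s^{t,x}>y)=\mathsf P(X_t^{s,y}<x),\tag{2.3}$$
because both sides solve the linearised equation with datum $\mathbf 1_{x>y}$.

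Put $\|Y\|_\psi=\inf\{\varkappa:\mathbb Ee^{Y^2/\varkappa^2}\le2\}$ and
$$\|\phi\|_*=\sup_{x\ne y}\frac{|\phi(x)-\phi(y)|}{(1\wedge|x-y|^{1/20})(1+|x|+|y|)}.$$
Suprema of explicit Gaussian fields are estimated by Dudley's bound, concentration and union bounds, without further comment.

### 2.2 Three basic estimates

**Lemma 2.1.** *Let $t,\ell\le1$. The following hold uniformly over all systems.*

(a) *Let the datum be deterministic, and let the potential be $W_{[1/\ell,\infty)}$ plus a deterministic one. Then $\|\sup_I|h(t,\cdot)-\mathbb Eh(t,\cdot)|\|_\psi\le C\ell^{1/4}$ for every unit interval $I$.*

(b) *For (2.1), $\mathbb E\|h(t)\|_*\le C(1+\|h(0)\|_*)$.*

(c) *$|m_1-m_{1/n}|\le Cn$ for $n\in\mathbb N$.*

*Proof.* (a) The Malliavin derivative satisfies $\|Dh(t,x)\|^2\le\int_{|k|\ge1/\ell}dk/(2\pi k^2)\le\ell$. The function $x\mapsto\mathsf P(\bar X_s^{t,x}>y)$ is increasing with values in $[0,1]$. Hence, for $x<x'$,
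$$\|Dh(t,x')-Dh(t,x)\|^2\le\int_0^t\mathsf E(\bar X^{t,x'}_s-\bar X^{t,x}_s)\,ds.$$
The right side is the increment of an increasing function whose total increase over $I$ is at most $3$. So $\{Dh(t,x):x\in I\}$ is covered by $1+3/r^2$ balls of radius $r$.

Let $\xi'$ be an independent copy of $\xi$. Given $\xi$, the variable $\sup_I|\langle Dh,\xi'\rangle|$ therefore has $\psi$-norm at most $C\sqrt{\ell\log(2/\ell)}$. Pisier's inequality [P, Thm 2.2] states that
$$\mathbb E\Phi(F-\mathbb EF)\le\mathbb E\Phi(\tfrac\pi2\langle DF,\xi'\rangle)$$
for convex $\Phi$ and vector-valued Lipschitz $F$. Applying it on finite subsets of $I$ proves (a).

(b) Below, $Y$ and $Y_\ell$ are nonnegative variables with uniformly bounded means. By (a), and by (2.2) with $\Psi=W_{[0,1)}$,
$$|h^p(t,x)-px+tm_t(p)|\le Y(1+|x|).\tag{2.4}$$
Comparing $h$ with $h^0$ by (2.2) now bounds the increments of $h$ over distances at least $1$.

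Let $h_\ell$ be the conditional expectation of $h(t)$ given $W_{[0,1/\ell)}$. By (a), $|h(t,x)-h_\ell(x)|\le\ell^{1/4}Y_\ell(1+|x|)$. The remaining potential is stationary, so translating $h_\ell$ amounts to translating the datum and $W_{[0,1/\ell)}$. Thus (2.2) gives, for $|y|\le1$,
$$|h_\ell(x+y)-h_\ell(x)|\le C\big(\|h(0)\|_*|y|^{1/20}+|y|\ell^{-3}Y_\ell\big)(1+|x|).$$
Take a dyadic $\ell\asymp|y|^{1/4}$, and note that $\sum_\ell\ell^{1/20}Y_\ell$ has bounded mean.

(c) Restart at time $s$ from the datum $px$. Then (2.2) and (2.4) give $|(s+t)m_{s+t}-sm_s-tm_t|\le C$ for $s,t\le1$. Iterate this. ∎

**Lemma 2.2.** *Let $1\le k_1\le k_2\le1/\delta$. Deleting $W_{[k_1,k_2)}$ from the potential changes $h(1,0)$ by at most a random variable of mean $C(1+\log(k_2/k_1))$. This variable depends neither on the datum nor on the rest of the potential. For $W_{[0,1)}$ the same holds with mean $C$.*

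*Proof.* The last claim follows from (2.2). For the first, it suffices to treat $k_2\le2k_1$. Rescale by $1/n$, where $n=\lceil k_1\rceil$, and let $\Psi_i$ be the increment of the deleted potential after time $i$. Set
$$F_i(k)=\sup_{s\in[i,i+1],\,y}\frac{(|\Psi_i|+|\partial_x\Psi_i|+|\partial_x^2\Psi_i|)(s,y)}{1+|y-k|}.$$
These variables have bounded $\psi$-norm and are independent for different $i$.

Apply (2.2) on each unit time interval. Each step of $\bar X$ has bounded mean length. So the rescaled change is at most $Cn+C\Sigma$, where
$$\Sigma=\sup\sum_{i<n}\big(F_i(j_{i+1})-|j_{i+1}-j_i|\big)$$
and the supremum runs over integer sequences with $j_n=0$. Summing over these sequences gives $\mathbb Ee^\Sigma\le C^n$. ∎

After deleting a range of frequencies, one can average over the finer ones.

**Lemma 2.3.** *Let $\delta\le\ell_*\le\Delta\le\ell\le1$. Let $h$ have potential $W^c+W_{[1/\ell_*,\infty)}$, where $W^c=W_I$ with $I\subset[1,1/\ell)$. There is a $1$-Lipschitz function $\hat m$ with*
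$$|\hat m-m_\Delta|\le C(1+\log(\Delta/\ell_*))$$
*such that the following holds. Let $t\in\Delta\mathbb N_0$, $|x-x'|\le\Delta$ and $\Lambda\ge0$. If $h(t,\cdot)\ge z+q(\cdot-x)-\Lambda(\cdot-x')^2$, then*
$$h(t+\Delta,x)\ge z-\Delta\hat m(q)+W^c(t+\Delta,x)-W^c(t,x)-C\Delta\big(1+\Lambda\Delta+\mathcal E\big).$$
*The symmetric upper bound also holds. The random variable $\mathcal E\ge0$ is indexed by $(t,\lfloor x/\Delta\rfloor,\lfloor q\rfloor)$, does not depend on $h$, and satisfies $\|\mathcal E\|_\psi\le C(\ell_*/\Delta)^{1/4}+C(\Delta/\ell)^{1/2}$.*

*Proof.* Let $\hat m$ be the effective flux at time $\Delta$ for the potential $W_{[1/\ell_*,\infty)}$. Lemma 2.2 compares it with $m_\Delta$.

Use (2.2) to compare $h$ with the solution for this potential started at time $t$ from slope $\lfloor q\rfloor$. Rounding the slope costs $C\Delta$, and the parabola costs $C\Lambda\Delta^2$. The integral in (2.2) gives the second contribution to $\mathcal E$. Lemma 2.1(a), after rescaling by $\Delta$, gives the first. ∎

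### 2.3 Formulation

We use the following result [OPW, Thm 2]. Let $B_m$ be independent two-sided standard Brownian motions. There is $\gamma\in(0,\infty)$ such that, as $M\to\infty$ through powers of two,
$$\mathbb E\max_{x_0=x_M=0}\ \sum_{m<M}\Big(B_m(x_m)-\tfrac12(x_{m+1}-x_m)^2\Big)=(\gamma+o(1))M\log M.\tag{2.5}$$
All cube roots below are real. The main result of this section is the following.

**Lemma 2.4.** *Given $\tau,\eta_0,C_0>0$, there is $C$ such that for all large $R$ and all $A\in[1,2R]$ there are $\Delta,\delta>0$ with the following property. Let $g$ be smooth on $[0,\tau]\times\mathbb R$, with*
$$|g_p|\le R/A,\qquad|g_{pp}|,|g_{ppp}|,|g_s|,|g_{sp}|,|g_{ss}|\le C_0,\qquad g_s\ge\gamma g_{pp}^{1/3}+\eta_0.$$
*If a $\delta$-system satisfies $m_\Delta\le Ag(0,\cdot/R)$, then $m_1\le Ag(\tau,\cdot/R)+C\log R$.*

The symmetry $h\mapsto-h$ gives the corresponding statement for subsolutions.

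The proof needs a variant of (2.5). Fix $T\le1$ and put $\sigma=T/M$. Let $V_m$ be independent stationary Gaussian fields with spectral density $\sigma/(2\pi k^2)$ on $1\le|k|<M$. For $b\ne0$ set
$$\chi^b(x)=\operatorname*{ext}_{x_M=x}\ \sum_{m=0}^{M-1}\Big(V_m(x_m)+\frac{(x_{m+1}-x_m)^2}{2b\sigma}\Big).$$
Here ext means the minimum if $b>0$ and the maximum if $b<0$.

**Lemma 2.5.** *For fixed $b$ and $T$, $\mathbb E\chi^b(x)=-(\gamma b^{1/3}T+o(1))\log M$.*

*Proof.* By symmetry and stationarity it suffices to study $\chi^{-b}(0)$ for $b>0$. Let $\Phi_z(V,b)$ be this maximum under the extra constraint $x_0=z$.

Shearing the paths gives $\mathbb E\Phi_z=\mathbb E\Phi_0-z^2/(2bT)$. Each $\Phi_z$ is a $1$-Lipschitz functional of the noise. Rounding $x_0$ to $\mathbb Z/M$ in the direction of $x_1$ raises the kinetic term by at most $C/M$. It changes $V_0$ by at most $M^{-1}$ times a local supremum of $|V_0'|$. Hence
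$$0\le\mathbb E\chi^{-b}(0)-\mathbb E\Phi_0(V,b)\le C\sqrt{\log M}.$$

Let $V'_m$ supply the missing frequencies, so that $V_m+V'_m$ is $\sqrt\sigma B_m$ plus a centred constant. By (2.5) and Brownian scaling,
$$\mathbb E\Phi_0(V+V',b)=(\gamma b^{1/3}T+o(1))\log M.$$
Whenever $1/b=1/b'+1/b''$, we have $\Phi_0(U+U',b)\le\Phi_0(U,b')+\Phi_0(U',b'')$. Apply this in both directions with $b'$ close to $b$. It then remains to show $\mathbb E\Phi_0(\pm V',b'')=o(\log M)$.

Put $L=\sum|x_{m+1}-x_m|$. The kinetic term is at least $L^2/(2b''T)$. For the part $U_m$ of $V'_m$ with frequencies above $M$,
$$\mathbb E\sup_y\big(|U_m(y)|-|y|/M\big)\le C\sqrt{\log M}/M.$$
These parts thus contribute at most $L$ plus a variable of mean $C\sqrt{\log M}$. By summation by parts, the frequencies below $1$ contribute at most $(Z+L^{1/2})L$, with $\|Z\|_\psi\le C$. This proves the claim. ∎

### 2.4 Proof of Lemma 2.4

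We choose constants in this order: $\eta$ small, $B$ large, $T$ small with $BT\le1$, $M$ a large power of two, and finally $R$ large. Constants $C'$ depend only on $C_0$ and $\eta$. In Steps 2–4, constants $C$ may also depend on $\eta_0,B,T$, but not on $M,R,A$.

*Step 1. A tree of boxes.* Set
$$\theta=(AR)^{-1/3},\qquad\vartheta=R\theta\in[1,R],\qquad J=\Big\lfloor\frac{\tau}{\theta^2\log M}\Big\rfloor,\qquad\ell_j=\frac{M^{-j}}{T\vartheta^2},$$
and let $\Delta=M^{-J}\lceil R\rceil^{-40}$ and $\delta=\ell_*=\Delta\lceil R\rceil^{-40}$.

Delete the frequencies in $[0,1/\ell_0)$ and in $[1/\ell_J,1/\ell_*)$. By Lemma 2.2 this changes $m_1$ by $O(\log R)$. Let $h$ be the resulting solution with datum $p_0x$. Put $W_i=W_{[1/\ell_i,1/\ell_{i+1})}$ for $0\le i<J$, and
$$G_j(p)=Ag\big((J-j)\theta^2\log M,\ p/R\big)+C_1\log R.$$
Here $C_1$ is so large that $G_J$ exceeds $\hat m$ plus the constant in Lemma 2.3.

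A *box* $Q=(j,t,x,p)$ has velocity $v=G_j'(p)$ and coordinates
$$z_Q(s,y)=(t+\vartheta^2\ell_js,\ x+v\vartheta^2\ell_js+\ell_jy),\qquad s\in[0,T].$$
All physical times that we use are multiples of $\Delta$. Define
$$W_i^Q(s,y)=\frac1{\vartheta\ell_j}\sum_r\big(W_i(r)-W_i(r-\Delta)\big)\big(x+v(r-t)+\ell_jy\big),$$
summing over the multiples $r$ of $\Delta$ in $(t,t+\vartheta^2\ell_js]$. This field has independent increments in $s$. Its spectral density is $s/(2\pi k^2)$ on $M^{i-j}\le|k|<M^{i-j+1}$.

Put $S^Q=\sum_{i<j}W_i^Q$ and $\tilde S(s,y)=S^Q(s,y)-S^Q(s,0)$. Define
$$h^Q(s,y)=\frac{h(z_Q(s,y))-p\ell_jy-(pv-G_j(p))\vartheta^2\ell_js}{\vartheta\ell_j}-S^Q(s,0),$$
$$d(Q)=\frac1T\Big(\inf_y\big(h^Q(0,y)+y^2\big)-\inf_{|y|\le1}h^Q(T,y)\Big).$$
For $Q_0=(0,0,0,p_0)$ we have $h^{Q_0}(0,\cdot)=0$, and therefore
$$-\mathbb Eh(1,0)\le G_0(p_0)+\mathbb Ed(Q_0)/\vartheta.$$
Since $A\theta^2\le1$, the rounding in $J$ changes $G_0$ by a bounded amount. So it suffices to bound $\mathbb Ed(Q_0)$ from above, uniformly in $R,A,p_0$.

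For $j<J$, the *children* of $Q$ are
$$Q'=(j+1,\ z_Q(n\sigma,k/M),\ p+\vartheta q),\qquad0\le n<M,\quad k,q\in\mathbb Z.$$
Let $F(q)=\vartheta\big(G_{j+1}(p+\vartheta q)-G_j(p)-\vartheta qv\big)$ and $b_0=\vartheta^3G_j''(p)\in[-C_0,C_0]$. Taylor's formula gives $|F'(q)|\le C'(1+|q|)$ and
$$F(q)\le\tfrac12(b_0+\eta)q^2-(\gamma b_0^{1/3}+\eta_0)\log M+1\qquad\text{for }|q|\le\theta^{-3/4}.\tag{2.6}$$
With $C_0$ in place of $b_0$ in the quadratic term, (2.6) holds for all $q$.

The point $(s',y')$ of $Q'$ is the point $(s,y)=\big(n\sigma+s'/M,\ (k+s'F'(q)+y')/M\big)$ of $Q$. Up to an additive constant,
$$h^{Q'}(s',y')=Mh^Q(s,y)-qy'-s'\big(qF'(q)-F(q)\big)+MS^Q(s,0)-S^{Q'}(s',0).$$
Write $\nabla_n$ for the increment from $s=n\sigma$ to $s=(n+1)\sigma$. If $k=\lfloor My-TF'(q)\rfloor$, the definition of $d(Q')$ yields
$$\begin{aligned}h^Q((n+1)\sigma,y)\ge{}&\inf_z\big[h^Q(n\sigma,z)+q(y-z)+M(z-k/M)^2\big]\\&-\sigma F(q)-\sigma d(Q')+M^{-1}S^{Q'}(T,0)-\nabla_nS^Q(0).\end{aligned}\tag{2.7}$$

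*Step 2. From the children to the parent.* The fields $V_n=\nabla_nW_j^Q$ are as in Lemma 2.5. Put
$$Z=\sup_{s,y}\big(|\tilde S_y|+|\tilde S_{yy}|-|y|\big)_+,\qquad Y=\sup_{n,y}\big(M|\partial_y(V_n+\nabla_n\tilde S)|-|y|\big)_+.$$
Let $b_1$ be the element of $\eta(\mathbb Z+\frac12)$ in $[b_0+2\eta,b_0+3\eta)$. Define $b_*$ in the same way from $C_0$. Take $b=b_1$ if $Y\le\theta^{-1/2}$, and $b=b_*$ otherwise.

Our barrier is
$$\varphi_n(x)=\operatorname*{ext}_{x_n=x}\Big[-2x_0^2+\sum_{m<n}\Big(U_m(x_m)+\frac{(x_{m+1}-x_m)^2}{2b\sigma}\Big)\Big],\qquad U_m(y)=V_m(y)+\nabla_m\tilde S(y)-B\sigma y^2.$$
For small $T$ the kinetic term is coercive, so extremisers exist. Their momenta $q_m=(x_{m+1}-x_m)/(b\sigma)$ satisfy $q_m=q_{m-1}+U_m'(x_m)$, with $q_{-1}=-4x_0$. Hence
$$\max|q_m|\le Y+7\max|x_m|\le Y+7|x|+7|b|T\max|q_m|.$$
It follows that $\varphi_n$ is locally Lipschitz, with $|\varphi_n'(x)|\le2Y+14|x|$.

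Let
$$\hat\varphi_n(y)=\max_x\big[\varphi_n(x)-\tfrac M2(x-y)^2\big],\qquad\iota_n=\inf\big(h^Q(n\sigma,\cdot)-\hat\varphi_n\big).$$
Fix $y$, and let $x$ be a maximiser for $\hat\varphi_{n+1}(y)$. Put $\bar q=M(x-y)$ and $x'=x-b\sigma\bar q$. Then $|\bar q|\le4Y+28|y|$, and
$$\varphi_{n+1}(x)\le\varphi_n(x')+U_n(x')+\tfrac12b\sigma\bar q^2.\tag{2.8}$$
For $b>0$, (2.8) is immediate. For $b<0$, a maximising path gives a parabola touching $\varphi_{n+1}$ from below at $x$. Its slope must equal the slope $\bar q$ of the parabola touching from above, so this path has $x_n=x'$.

Choose the child with $q=\lfloor\bar q\rfloor$ and $k=\lfloor My-TF'(q)\rfloor$. Put $e=k-My+bT\bar q$, so that $|e|\le C'(1+T|q|)$. In (2.7), use
$$h^Q(n\sigma,z)\ge\iota_n+\varphi_n(x')-\tfrac M2(x'-z)^2,$$
and substitute $\zeta=M(z-y+b\sigma\bar q)$. The infimum in (2.7) is then at least
$$\iota_n+\varphi_n(x')-\tfrac M2(x-y)^2+b\sigma q\bar q+M^{-1}\inf_\zeta\big[(\bar q-q)\zeta-\tfrac12\zeta^2+(\zeta-e)^2\big].$$
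The last infimum is at least $-1-3e^2$. Together with (2.8), this gives
$$h^Q((n+1)\sigma,y)-\hat\varphi_{n+1}(y)\ge\iota_n+\sigma\Big[\tfrac b2q^2-F(q)+Bx'^2-d(Q')-C'Tq^2-C-\frac{|\mathcal M|}T\Big],\tag{2.9}$$
where
$$\mathcal M=\sum_{i\le j}\mathcal M_i(Mx'-k),\qquad\mathcal M_i(z)=W_i^{Q'}(T,0)-M\nabla_nW_i^Q\big((k+z)/M\big).$$

We have $|Mx'-k|+T|F'(q)|\le r:=C'(1+|q|)$. For $|z|\le r$, the variance of $\mathcal M_i(z)$ is at most
$$C'\min(r,r^2M^{i-j})\le C'r^{3/2}M^{(i-j)/2},$$
and that of $\mathcal M_i'(z)$ is at most $M^{i-j}$. Define
$$N(Q')=r^{-7/8}\sum_{i\le j}\sup_{|z|\le r}|\mathcal M_i(z)|.$$
Its $i$-th summand has $\psi$-norm at most $C'2^{i-j}$. By Young's inequality, $|\mathcal M|/T\le\eta q^2/8+C+CN^{16/9}$.

If $b=b_1$ and $|q|>\theta^{-3/4}$, then $|q|\le56|y|$. So in every case (2.6) implies
$$\tfrac b2q^2-F(q)\ge\tfrac\eta2q^2-C'y^2+(\gamma b_0^{1/3}+\eta_0)\log M-1.$$
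Also $y^2+(k/M)^2\le4x'^2+C'(1+q^2)/M^2$. By the choice of $B,T,M$, (2.9) therefore gives $\iota_{n+1}\ge\iota_n-\sigma\mathcal D$, where
$$\mathcal D=\sup_{Q'}\Big[d(Q')-\tfrac\eta8q^2-\frac{k^2}{M^2}+CN(Q')^{16/9}\Big]-(\gamma b_0^{1/3}+\eta_0)\log M+C.$$

It remains to bound the barrier at the final time. Write $1/b=1/(b+\eta/4)+1/b''$, so that $0<b''\le C'$. Let $|x|\le1$ and $L=\sum|x_{m+1}-x_m|$. Summation by parts gives
$$\Big|\sum_m\nabla_m\tilde S(x_m)\Big|\le Z+1+(Z+1+L)L.$$
Splitting the kinetic term, we obtain for either sign of $b$
$$\varphi_M(x)-\chi^{b+\eta/4}(x)\ge\inf_{L\ge0}\Big[\frac{L^2}{2b''T}-ZL-C'(1+Z+L^2)\Big]\ge-C'(1+Z+TZ^2).$$

Put $\Theta_b=-\min_{|m|\le M}\chi^{b+\eta/4}(m/M)$. We have $\hat\varphi_0(y)\le-y^2$, and $\hat\varphi_M(y)\ge\varphi_M(m/M)-1$ for the nearest grid point $m/M$. We conclude that
$$d(Q)\le\mathcal D+\frac{\Theta_{b_1}}T+C'Z^2+C+C\theta^{1/2}\big(Y^2+\Theta_{b_1}^2+\Theta_{b_*}^2\big).\tag{2.10}$$
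The last term accounts for the event $Y>\theta^{-1/2}$.

*Step 3. The last level.* Let $j=J$. Define $F$ as before, with $G_J$ in place of $G_{j+1}$, so that $F(q)\le C_0q^2$. Let
$$\mathcal E^*=\sup_{s,y,q}\big(\vartheta\mathcal E-|y|-|q|\big)_+,$$
where $\mathcal E$ belongs to the step ending at $z_Q(s,y)$ with slope $p+\vartheta q$. We have $\|\vartheta\mathcal E\|_\psi\le CR^{-9}$, and a unit range of $(y,q)$ involves only polynomially many variables in $R$. Hence $\|\mathcal E^*\|_\psi\le1$.

We claim that
$$h^Q(s,y)\ge\inf_z\big(h^Q(0,z)+z^2\big)+\tilde S(s,y)-y^2-Bs\,(1+y^2+Z^2+\mathcal E^*).$$
At each $y$, the right side is touched from below by a parabola with slope $|q|\le Z+5|y|$ and opening $\Lambda\le C'(1+Z+|y|)$. Apply Lemma 2.3. Over one step it produces the increment of $\tilde S$, with a loss per unit of $s$ of at most
$$F(q)+C'\Lambda\vartheta^2\Delta/\ell_J+C'\vartheta\mathcal E.$$
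Since $\vartheta^2\Delta\le\ell_J$, this is at most $B(1+y^2+Z^2+\mathcal E^*)$. The claim follows by induction over the steps. Therefore
$$d(Q)\le(B+1)Z^2+B\mathcal E^*+C.\tag{2.11}$$

*Step 4. Summing over the tree.* Fix a deterministic chain $Q_0,\dots,Q_J$ of successive children. Call nonnegative variables $(H_j)$ *$\varkappa$-tame* if $H_j\le\sum_{i\le j}2^{i-j}H_{ij}$, where $H_{ij}$ depends only on $W_i$ and $\|H_{ij}\|_\psi\le\varkappa$. The $W_i$ are independent, so Jensen's inequality gives
$$\mathbb E\exp\Big(\sum_j\frac{H_j^2}{4\varkappa^2}\Big)\le2^J.\tag{2.12}$$
Along the chain, $Z$ is $C'\sqrt T$-tame and $N$ is $C'$-tame. The variables $Y$ and $|\Theta_b|$ are tame with a constant depending on $M$.

The variables $\Theta_{b_1}(Q_j)$ are independent, and each is a $1$-Lipschitz functional of the noise. Only finitely many values of $b_1$ occur. For small $\eta$ and large $M$, Lemma 2.5 and concentration thus give
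$$\mathbb E\Theta_{b_1}/T\le(\gamma b_0^{1/3}+\eta_0/2)\log M.$$

Take $\lambda=6/\eta_0$. Iterate (2.10), end with (2.11), and bound $e^{\lambda d(Q_0)}$ by a sum over chains. For each chain, Hölder's inequality separates five types of terms:

- The terms $\Theta_{b_1}/T$ are handled by Gaussian concentration.
- The terms $Z^2$ are handled by (2.12), because $T$ is small.
- The terms $N^{16/9}$ are handled by (2.12), because $16/9<2$.
- The terms with factor $\theta^{1/2}$ are handled by (2.12), because $R$ is large.
- The term $\mathcal E^*$ occurs once and has bounded $\psi$-norm.

The sum of $e^{-\lambda(\eta q^2/8+k^2/M^2)}$ over the children of a box is at most $CM^2$. Consequently
$$\mathbb Ee^{\lambda d(Q_0)}\le C\big(CM^{2-\lambda\eta_0/2}\big)^J=C(C/M)^J\le C.\qquad∎$$

## 3 Proof of the main theorem

### 3.1 Large amplitudes

Let $\omega_\delta(R)$ be the supremum of
$$|m_1(p+q)-2m_1(p)+m_1(p-q)|$$
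over all $\delta$-systems, all $p$ and all $|q|\le R$. Let $\omega=\lim_{\delta\downarrow0}\omega_\delta$. This function is increasing and $2$-Lipschitz, with $\omega(0)=0$.

**Lemma 3.1.** *For every $\alpha\in(0,1)$, $\omega(R)\le C_\alpha(1+R)^\alpha$.*

*Proof.* Suppose not. Take a large $R_1$ at which $\omega(r)r^{-\alpha}$ exceeds $1$ and attains its maximum over $[1,R_1]$. Let $R$ maximise $\omega(r)r^{-3/2}$ over $r\ge R_1$. This gives arbitrarily large $R$ with
$$A:=\omega(R)\ge R^\alpha,\qquad\omega(sR)\le A\max(s^\alpha,s^{3/2})\quad\text{for }sR\ge1.\tag{3.1}$$

We will apply Lemma 2.4 with $\tau,\eta_0,C_0$ depending only on $\alpha$. These constants and $R,A$ fix $\Delta$. We then take a $\delta$-system with $\delta$ so small that the second differences of $m_\Delta$ obey (3.1), up to an additive $1$, for the finitely many values of $s$ used below.

Let $\kappa^\alpha=1/100$. Let $g_0$ be the mollification of $A^{-1}m_\Delta(R\,\cdot)$ by an even smooth probability density supported in $[-\kappa,\kappa]$. Then $|m_\Delta-Ag_0(\cdot/R)|\le A/100$ and $|g_0'|\le R/A$. Each derivative of $g_0$ of order at least two is bounded in terms of $\alpha$.

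Let $\Gamma$ be smooth and odd, with $\Gamma'>0$. Choose it within $\eta_0$ of $\gamma w^{1/3}$, and equal to $\gamma w^{1/3}$ for $|w|\ge1/400$. Solve
$$w_s=\Gamma(w)_{pp},\qquad w(0)=g_0'',\qquad\text{and put}\quad g=g_0+\int_0^s\Gamma(w).$$
Then $g_{pp}=w$. By the classical theory [LSU, Ch. V], $g$ satisfies the derivative bounds of Lemma 2.4, with $C_0$ depending only on $\alpha,\Gamma,\tau$. By the maximum principle, the bounds on $w$ and $g_p$ persist.

We claim that $|w(\tau)|\le1/100$ for some $\tau$ depending only on $\alpha$. Let $s\ge1$ and $S=\Lambda\sqrt s$. The average of $w(s)$ against the tent of half-width $S$ at $p$ is
$$S^{-2}\big(g(s,p+S)-2g(s,p)+g(s,p-S)\big).$$
By (3.1) and $|g_s|\le C$, its modulus is at most $2S^{-1/2}+C\Lambda^{-2}$. Fix $\Lambda$ so that this is at most $1/200$.

Suppose $\bar w=\sup w(s)\ge1/100$, and put $z=\bar w-\max(w,1/400)$. After time $s$, the function $z$ is a nonnegative supersolution of a divergence form equation with coefficient $\Gamma'(\max(w,1/400))$. This coefficient is bounded above and below in terms of $\alpha$. The tent averages of $z(s)$ are bounded below as well. Aronson's Gaussian lower bound [A] gives $z(2s)\ge c(\alpha)>0$ everywhere.

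So each doubling of time lowers $\sup w$ by a fixed amount, until it is below $1/100$. The same holds for $-w$, and the claim follows.

Now take $\eta_0=1/(400\tau)$. Apply Lemma 2.4 and its symmetric version to $g\pm(1/100+2\eta_0s)$. Since $\log R=o(A)$, we get $|m_1-Ag(\tau,\cdot/R)|\le A/20$. Hence $\omega(R)\le A/100+A/5$, which contradicts $\omega(R)=A$. ∎

From now on $\alpha=1/30$. Consider a sequence of $\delta_n$-systems with $\delta_n\to0$. Every locally uniform subsequential limit $\bar m$ of $m_1-m_1(0)$ satisfies
$$|\bar m(p+q)-\bar m(p)-cq|\le C(1+|q|)^\alpha\tag{3.2}$$
for some $c$. Indeed, by Lemma 3.1, the quantity $2^{-k}(\bar m(p+2^kq)-\bar m(p))$ converges as $k\to\infty$, uniformly in $p$. Its total change is at most $C(1+|q|)^\alpha$. The limit is independent of $p$, additive and Lipschitz in $q$, and hence linear.

Call the sequence *centred* if $c=0$ for all such limits. By Lemma 2.1(c), rescaling by the reciprocal of an integer preserves this property. So for a centred sequence, any $\Delta\in1/\mathbb N$, any $P$ and all large $n$,
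$$|m_\Delta(p)-m_\Delta(q)|\le C(1+|p-q|)^\alpha\qquad\text{for }|p|,|q|\le P,\tag{3.3}$$
with a universal $C$.

### 3.2 Rough backgrounds

The next lemma says that large perturbations do not move, even on a very rough background. Its proof doubles the variables, as in [CL].

**Lemma 3.2.** *Take a centred sequence and a large integer $L$. For all large $n$, the following holds with probability at least $1/2$. Any two solutions with $\|h(0)\|_*\le2^L$ and $h'(0,x)\ge h(0,x)-Lx^2$ satisfy*
$$h'(1,0)\ge h(1,0)-CL^{2\alpha}.$$

*Proof.* Put $\Lambda=2^{100L}$, $\ell=1/\Lambda$, $\Delta=\ell L^{-20}$ and $\ell_*=\Delta L^{-20}$. Delete the frequencies in $[0,1)$ and in $[1/\ell,1/\ell_*)$. By Lemma 2.2, with probability at least $3/4$ this costs at most $C\log L$.

Let $W^c=W_{[1,1/\ell)}$, and define $\Psi_0=0$ and
$$\Psi_{t+\Delta}=e^{-\Delta|D|/L^2}\Psi_t+W^c(t+\Delta)-W^c(t).$$
The spectral density of $\Psi_t$ is at most $CL^2|k|^{-3}$ on $1\le|k|<\Lambda$. With probability at least $3/4$, for all grid times $t\le1$ and all $x,q$,
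$$\frac{|\Psi_t'(x)|}{L^2}+\frac{|\Psi_t''(x)|}{\Lambda L^2}+\frac{|(1-e^{-\Delta|D|/L^2})\Psi_t(x)|}\Delta\le C(1+|x|),\qquad\mathcal E\le1+|x|+\frac{|q|}\Lambda.$$
Indeed, each of the three Gaussian fields has variance $O(1/L)$, and a unit range of $(x,q/\Lambda)$ involves $2^{O(L)}$ cells.

Set $P_t(x,y)=(1+t)\big(\Lambda(x-y)^2+2Lx^2\big)$ and
$$\iota_t=\inf_{x,y}\big[(h'-\Psi)(t,x)-(h-\Psi)(t,y)+P_t(x,y)\big].$$
The bound on $\|h(0)\|_*$ gives $|h(0,x)-h(0,y)|\le1+x^2+\Lambda(x-y)^2$. Thus $\iota_0\ge-1$.

Fix $(x,y)$ and put $r=1+|x|+|y|$. Bound $P_t(x',y')$ above by its tangent plane at $(x,y)$ plus $C\Lambda((x'-x)^2+(y'-y)^2)$. The variables then separate. We obtain a lower parabola for $h'(t)$ at $x$ and an upper parabola for $h(t)$ at $y$. Their openings are at most $C\Lambda L^2r$, and their slopes are
$$q_1=\Psi_t'(x)-\partial_xP_t,\qquad q_2=\Psi_t'(y)+\partial_yP_t,\qquad|q_1-q_2|\le CL^2r.$$
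Lemma 2.3 now gives
$$(h'-\Psi)(t+\Delta,x)-(h-\Psi)(t+\Delta,y)+P_t(x,y)\ge\iota_t-\Delta\big(\hat m(q_1)-\hat m(q_2)+Cr\big).$$

If $r\le L^2$, the last bracket is at most $CL^{2\alpha}r$, by (3.3). Otherwise it is at most $CL^2r\le Cr^2$. On the other hand, $P_{t+\Delta}-P_t\ge\Delta L(r-1)^2/C$. Therefore $\iota_{t+\Delta}\ge\iota_t-C\Delta L^{2\alpha}$. Sum over $t$ and take $x=y=0$. ∎

### 3.3 Small amplitudes

In the rest of the paper, $\mathbb E$ and $\mathbb P$ also average over $B$.

**Lemma 3.3.** *Along a centred sequence, $\mathbb E|X_t^{s,y}-y|\to0$ for all $s\le t$, all $y$, and every datum with $\|h(0)\|_*<\infty$.*

*Proof.* For $t\in1/\mathbb N$ and $r\ge1$, let
$$V(t,r)=\limsup_n\ \sup_{\|h(0)\|_*\le r}t^{-1}\mathbb EX_t^{0,0}\ \le1.$$
We show that $V\le0$. Suppose instead that $V_0=V(t_0,r_0)>0$. Constants below may depend on $V_0,t_0,r_0$. We take an integer $N$ large, and then $n$ large.

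*Step 1. A nearly extremal scale.* Put $t_k=N^{-20k}t_0$, $r_k=N^{20k}r_0$ and $V_k=V(t_k,r_k)$. Consider a datum with $\|h(0)\|_*\le r_k$, and a particle started at a deterministic time from a point of $[-2,2]$. For $t\le1$, Lemma 2.1(b) gives
$$\mathbb P\big(\|h(t,X_t+\cdot)\|_*>r_{k+1}\big)\le CN^{-20}.$$
By the Markov property and translation invariance,
$$\mathbb E\big(\mathbb E[X_{t+t_{k+1}}-X_t\mid\mathcal F_t]-V_{k+1}t_{k+1}\big)_+\le CN^{-20}t_{k+1}.\tag{3.4}$$
Summing gives $V_k\le V_{k+1}+CN^{-20}$. Hence there is $k<N^{10}$ such that $v:=V_{k+1}$ satisfies
$$V_0/2\le v\le V_k+N^{-10}.$$

Rescale by $t_k$. For infinitely many $n$ there is a datum in the above class for which $X=X^{0,0}$ has $\mathbb EX_1\ge v-2N^{-10}$. Fix such an $n$ and such a datum.

Take the Doob decomposition of $X_t-vt$ on the grid of mesh $N^{-20}$. By (3.4), its predictable part has expected total variation at most $CN^{-10}$. Its martingale part has variance at most $CN^{-20}$. Thus
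$$\mathbb E\sup_{t\le1}|X_t-vt|\le CN^{-10}.\tag{3.5}$$

*Step 2. Nearby particles follow.* Let $w=N^{-5}$, and let $\mathcal S$ be the set of $(s,y)$ with $0\le s\le1/2$ and $y-vs\in[w,2w]$. For $(s,y)\in\mathcal S$ and $t\in[1/2,1]$, (3.4) gives $\mathbb E(X_t^{s,y}-vt)\le Cw$.

By (3.5), $X_s\le y$ with probability at least $1-Cw$. On this event $X_t^{s,y}\ge X_t$. This bounds the negative part of $X_t^{s,y}-vt$, and so
$$\mathbb E|X_t^{s,y}-vt|\le Cw.\tag{3.6}$$

*Step 3. Shifting the noise.* Let $g=2w^{-1/2}\mathbf 1_{\mathcal S}$. Then $\|g\|_{L^2}^2=2$ and $\int g=\sqrt w$. Let $X^{\lambda,s,y}$ be the particles for the noise $\xi+\lambda g$, and let $h'$ be the solution for $\xi+g$.

Normalise the added potential to vanish at $-\infty$. By (2.3), for $t\ge1/2$,
$$H(t,x):=(h'-h)(t,x)=\int_0^1\!\!\iint g(s,y)\,\mathsf P(X_t^{\lambda,s,y}<x)\,dy\,ds\,d\lambda+o(1).$$
The error is at most $\|\partial_x^{-1}(\mu(D)-1)g\|_\infty$, which vanishes as $n\to\infty$.

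Put $\ell=N^{-4}$. By (3.6), the Cameron–Martin theorem and the Cauchy–Schwarz inequality,
$$\mathbb P\big(|X_t^{\lambda,s,y}-vt|\ge v\ell/4\big)\le CN^{-1/2}.$$
Let $x_0=v(1+\ell)/2$. With probability at least $1-CN^{-1/2}$ we therefore have
$$H(\tfrac12,x)\ge0.9\sqrt w\quad\text{for all }x\ge x_0-v\ell/4,\qquad H(\tfrac12+\ell,x_0)\le0.1\sqrt w.\tag{3.7}$$
Also $H\ge-o(1)$ everywhere.

After time $1/2$, the functions $h$ and $h'-0.9\sqrt w$ solve the same equation. Rescale them by $\ell$ around $(1/2,x_0)$, and put $L=N^{11}$. On the event (3.7), the difference of their data is nonnegative on $[-v/4,v/4]$ and at least $-N^{3/2}$ everywhere. So it is at least $-Lx^2$. With probability at least $1-CN^{-20}$, the rescaled datum of $h$ has seminorm at most $r_{k+1}/(t_k\ell)\le2^L$.

By Lemma 3.2, with positive probability both (3.7) and
$$H(\tfrac12+\ell,x_0)\ge0.9N^{-5/2}-CN^{-4+22/30}$$
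hold. For large $N$ this is a contradiction. Hence $V\le0$.

*Step 4. Conclusion.* Reflection in $x$ gives the opposite bound. Thus $\mathbb EX^{0,0}_{1/j}\to0$ for every $j\in\mathbb N$, uniformly over $\|h(0)\|_*\le r$.

Take the Doob decomposition of $X^{s,y}$ with mesh $1/j$, and use Lemma 2.1(b), iterated if $t>1$. This gives
$$\limsup_n\mathbb E|X_t^{s,y}-y|\le C(j^{-1/2}+r^{-1}).$$
Let $j,r\to\infty$. ∎

### 3.4 Finishing the proof

*Centred sequences.* Let $F_t=\langle u(t),\varphi\rangle$. Its Malliavin derivative at time $s\le t$ is $\mu(D)$ applied to $y\mapsto\mathsf E\varphi(X_t^{s,y})$. By Lemma 3.3 and the Gaussian tails of the particles, this derivative converges in $L^2$ to $\mathbf 1_{[0,t]}\otimes\varphi$. The Poincaré inequality gives
$$F_t-\mathbb EF_t\to\xi(\mathbf 1_{[0,t]}\otimes\varphi)\qquad\text{in }L^2.$$

For the zero datum, $\mathbb EF_t=0$. Interpolate through the data $\lambda u_0$, and let $X^\lambda$ now denote their particles. Then
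$$\mathbb EF_t=\int_0^1\!\!\int u_0(y)\,\mathbb E\varphi(X_t^{\lambda,0,y})\,dy\,d\lambda\to\langle u_0,\varphi\rangle.$$
On bounded time intervals, the same formulas bound both $\|D(F_t-F_s)\|$ and $|\mathbb E(F_t-F_s)|$ by $C|t-s|^{1/2}$. Gaussian concentration and Kolmogorov's criterion make the convergence locally uniform in $t$.

*The counterterm.* Consider any sequence of $\delta_n$-systems with $|f_n'|\le1/2$ and $\delta_n\to0$. Put $c_n=m_1(1)-m_1(0)$. Along a subsequence, $m_1-m_1(0)$ converges to a function with some slope $c$ in (3.2). The fluxes $f_n-cp$ then form a centred sequence.

For these fluxes, the derivative of the effective flux at $p$ is $-\mathbb E\bar X_0^{1,0}$. It tends to zero by Lemma 3.3 and (2.3). Integrating over $p\in[0,1]$ gives $c_n\to c$. So the fluxes $f_n-(c_n+o(1))p$ always form a centred sequence.

If the odd part of $f_n-cp$ is uniformly bounded, then so is that of its effective flux, by reflection and comparison. In that case $f_n-cp$ is itself centred.

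*Reduction to systems.* Replacing $u$ by $\lambda^{-1/2}u(\lambda t,x)$, we may assume $\|a\|_\infty\le1/2$. Define $c_\varepsilon=m_1(1)-m_1(0)$ for the flux $f$, the viscosity $\nu_\varepsilon$ and the noise $\xi^\varepsilon$.

Let $\varepsilon_n\to0$. For each $n$, mollifying $f$ and raising the viscosity by sufficiently small amounts changes the solution and $c_{\varepsilon_n}$ arbitrarily little. Next, replace the multiplier $\hat\rho(\varepsilon_nk)$ by $1$ for $|k|\le\varepsilon_n^{-1/4}$ and by $0$ for $|k|\ge\varepsilon_n^{-2}$. The change $\Psi$ in the potential satisfies
$$\sup_x\frac{|\Psi|+|\Psi_x|+|\Psi_{xx}|}{1+|x|}\to0$$
in $L^1$, locally uniformly in time. By (2.2), this change is negligible too. We are left with a sequence of $\delta_n$-systems with $\delta_n\to0$, to which the two preceding parts apply. This proves Theorem 1.1. ∎
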